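\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[A short proof of Allen--Cahn energy quantization]{A short proof of energy quantization for the inhomogeneous Allen--Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nguyen and Wang showed that uniformly bounded phase fields in $\R^{n+1}$ with bounded energy and with Allen--Cahn mean curvature bounded in $L^{q_0}$, $q_0>n$, equidistribute their energy and converge to an integral varifold with mean curvature in $L^{q_0}$. We give a short proof. Its main step is an integration by parts which bounds the positive part of the discrepancy by $C\e^{1/2}$ in $L^1$. The argument works in every dimension for every $q_0\geq2$. In the only other case of the original statement, $n=1$ and $1<q_0<2$, we give a counterexample.
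\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subset\R^{n+1}$, $n\geq1$, be open and let $W(t)=\frac12(1-t^2)^2$. We study weak solutions of
\begin{equation}\label{AC}
\e\Delta u_\e-\frac{W'(u_\e)}{\e}=f_\e\quad\text{in }\Omega
\end{equation}
along a sequence $\e\to0$. Here $-f_\e$ is the $L^2$ gradient of the Allen--Cahn energy
\[
E_\e(u_\e)=\int_\Omega\left(\frac{\e|\nabla u_\e|^2}{2}+\frac{W(u_\e)}{\e}\right)dx .
\]
If $\eta$ is a compactly supported vector field, the deformation $u_\e(x+s\eta(x))$ changes the energy at the rate $-\int f_\e\langle\nabla u_\e,\eta\rangle$. So when $\e|\nabla u_\e|^2dx$ is regarded as a diffuse area element, the quotient $f_\e/(\e|\nabla u_\e|)$ is the corresponding mean curvature.

The link between $E_\e$ and area goes back to the $\Gamma$-convergence theorem of Modica--Mortola \cite{MM77}. For critical points, Hutchinson--Tonegawa \cite{HT00} proved that the energy concentrates on a stationary varifold whose multiplicity is an integer times
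\[
\sigma=\int_{-1}^1\sqrt{2W(s)}\,ds .
\]
R\"oger--Sch\"atzle \cite{RS06} obtained integrality in $\R^2$ and $\R^3$ from a bound on $\e^{-1}\int f_\e^2$, and Tonegawa--Tsukamoto \cite{TT20} treated advection terms with Sobolev bounds in all dimensions. Nguyen--Wang \cite[Theorem 1.1]{NW24} then assumed an $L^{q_0}$ bound on the diffuse mean curvature with $q_0>n$, in analogy with Allard's compactness theorem \cite{All72}. We give a short proof of their theorem, in the following form.

\begin{theorem}\label{main}
Let $n\geq1$ and $2\leq q_0<\infty$. Suppose that $u_\e\in W^{1,2}(\Omega)$ and $f_\e\in L^1(\Omega)$ satisfy \eqref{AC} and
\begin{gather}
E_\e(u_\e)\leq E_0,\qquad \|u_\e\|_{L^\infty(\Omega)}\leq c_0,\label{bounds}\\
\int_\Omega\left(\frac{|f_\e|}{\e|\nabla u_\e|}\right)^{q_0}\e|\nabla u_\e|^2\,dx\leq\Lambda_0 .\label{curvature}
\end{gather}
Then a subsequence of the associated varifolds $V_\e$ converges to a varifold $V$, and
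\begin{enumerate}
\item $\sigma^{-1}V$ is an integral $n$-varifold;
\item $V$ has generalized mean curvature $H_V$, with $\int_\Omega|H_V|^{q_0}\,d\|V\|\leq\Lambda_0$;
\item the discrepancy $\frac{\e}{2}|\nabla u_\e|^2-\frac1\e W(u_\e)$ tends to $0$ in $L^1_{loc}(\Omega)$.
\end{enumerate}
\end{theorem}

For $q_0=2$ the integrand in \eqref{curvature} means $f_\e^2/\e$. For $q_0>2$ it is $+\infty$ where $\nabla u_\e=0\neq f_\e$, and $0$ where $f_\e=0$. As in the proofs in \cite{NW24}, the three bounds are assumed together, and integrality is understood after division by $\sigma$.

The range $q_0\geq2$ contains the range $q_0>n$ whenever $n\geq2$. This leaves only $n=1$ and $1<q_0<2$, and there the statement is false.

\begin{remark}\label{counterexample}
Let $1<q_0<2$, $\Omega=(0,1)^2$ and $u_\e(x)=1-\e^{1/2}+\e^{2/(2-q_0)}x_1$. Then $|f_\e|=|W'(u_\e)|/\e\leq C\e^{-1/2}$, so the integral in \eqref{curvature} is at most $C\e^{3-3q_0/2}\to0$. Moreover $W(u_\e)/\e\to2$ and $\e|\nabla u_\e|^2\to0$ uniformly, so \eqref{bounds} holds. But the discrepancy tends to $-2$, and $\|V\|=2\mathcal L^2$ is not $1$-rectifiable. The argument of \cite{NW24} also needs $q_0\geq2$, since it applies H\"older's inequality with exponent $q_0/2$.
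\end{remark}

The case $q_0=2$ removes the dimension restriction from the theorem of R\"oger--Sch\"atzle for uniformly bounded sequences.

\begin{corollary}
Let $n\geq1$. Assume \eqref{AC}, \eqref{bounds}, $V_\e\to V$ and $L:=\liminf\e^{-1}\int_\Omega f_\e^2<\infty$. Then $\sigma^{-1}V$ is integral and $\int_\Omega|H_V|^2d\|V\|\leq L$.
\end{corollary}
\begin{proof}
For each $\Lambda_0>L$, apply Theorem \ref{main} with $q_0=2$ to a subsequence, on bounded open subsets of $\Omega$.
\end{proof}

We now describe the proof and the origin of its ingredients. Section \ref{sec:prelim} fixes notation and states the three classical theorems that we use.

Section \ref{sec:discrepancy} contains the main estimate, Proposition \ref{positive}: the positive part of the discrepancy is $O(\e^{1/2})$ in $L^1_{loc}$. Applying Bochner's formula to the discrepancy is Modica's idea \cite{Mod85}, and perturbing $W$ by a small concave function is a device from \cite{Che96,HT00,RS06}. Those papers go on to use the maximum principle. We integrate instead, against a weight which cancels the term that has no sign. This step appears to be new. It replaces the $L^p$ bootstrap, the auxiliary Dirichlet problems and the decomposition into good and bad balls in \cite[Section 3]{NW24}.

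In Section \ref{sec:rectifiability} we integrate the monotonicity formula from scale $\e$ upwards, at points selected by Besicovitch's theorem. The discrepancy costs only $\e^{1/2}|\log\e|$. A single inequality then gives both the lower density bound and equidistribution, and no upper density bound is needed. The selection of good points, and the use of $\int_0dr/r=\infty$ to remove the negative part of the discrepancy, are adapted from \cite{Ilm93,HT00,RS06}.

In Section \ref{sec:integrality} we find the multiplicity by counting transitions on one line normal to the tangent plane. The line is provided by Allard's strong constancy lemma \cite{All86}, which we reprove by the singular integral argument of \cite{DDG18}. De Rosa--Pigati \cite[Section 7]{DRP25} used slicing in this way for stable solutions of a homogeneous anisotropic equation; see also \cite[Appendix B]{LPS26}. We have neither stability nor pointwise derivative bounds, but an $L^2$ bound for the Hessian is enough. This avoids the multi-sheet monotonicity formula and the compactness argument at scale $\e$ of \cite{HT00,RS06,NW24}.

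\section{Preliminaries and notations}\label{sec:prelim}
We often write $u,f$ for $u_\e,f_\e$, and we assume $\e<1$. Set
\[
e_\e=\frac{\e|\nabla u|^2}{2}+\frac{W(u)}{\e},\qquad
\xi_\e=\frac{\e|\nabla u|^2}{2}-\frac{W(u)}{\e},\qquad \mu_\e=e_\e\,dx .
\]
Thus $|\xi_\e|\leq e_\e$ and $\e|\nabla u|^2=e_\e+\xi_\e$. We identify $\xi_\e$, its positive part $\xi_{\e,+}$ and $|\xi_\e|$ with the measures having these densities. Constants $C$ may depend on $n,q_0,E_0,c_0,\Lambda_0$ and on the sets and cutoff functions in use. They never depend on $\e$ or on the parameter $\tau\in(0,\frac12]$ used below. Dependence on $\tau$ is shown by a subscript. We will use the elementary inequalities
\begin{equation}\label{elementary}
\sqrt{2W(u)}\,|\nabla u|\leq e_\e,\qquad |W'(u)|\leq2c_0\sqrt{2W(u)},\qquad W(s)\geq\frac{\tau^2}{2}\ \text{ for }|s|\leq1-\tau .
\end{equation}

An $n$-varifold is a Radon measure $V$ on $\Omega\times G(n+1,n)$, where hyperplanes are identified with orthogonal projections; see \cite{Sim83}. Its weight is denoted by $\|V\|$, and its first variation is $\delta V(\eta)=\int S\cdot\nabla\eta(x)\,dV(x,S)$. It has generalized mean curvature $H_V$ if $\delta V(\eta)=-\int\langle H_V,\eta\rangle\,d\|V\|$ for all $\eta\in C^1_c(\Omega;\R^{n+1})$. With $\nu=\nabla u/|\nabla u|$, the varifold associated to $u_\e$ is
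\[
V_\e(\varphi)=\int_{\{\nabla u\neq0\}}\varphi(x,I-\nu\otimes\nu)\,d\mu_\e .
\]
By the energy bound we may pass to a subsequence with $V_\e\to V$ and $\mu_\e\to\mu$.

\subsection*{Three classical theorems}
\begin{itemize}
\item[(A)] \emph{Besicovitch's covering and differentiation theorem} \cite[Chapter 2]{Mat95}. Let $\alpha,\beta$ be Radon measures on $\R^{n+1}$. If each point of a bounded set $S$ is the centre of a closed ball $B$ of radius at most $1$ with $\alpha(B)\leq t\beta(B)$, then $\alpha(S)\leq C(n)\,t\,\beta(\R^{n+1})$. Also, $\beta(\bar B_r(x))/\alpha(\bar B_r(x))$ has a finite limit as $r\to0$ for $\alpha$-a.e.\ $x$.
\item[(B)] \emph{Allard's rectifiability theorem} \cite[5.5]{All72}, \cite[\S42]{Sim83}. An $n$-varifold $V$ with locally bounded first variation is rectifiable if $\liminf_{r\to0}r^{-n}\|V\|(B_r(x))>0$ for $\|V\|$-a.e.\ $x$.
\item[(C)] \emph{The Calder\'on--Zygmund inequality} \cite[Chapters II--III]{Ste70}. If $\Gamma$ is the fundamental solution of $\Delta$ on $\R^n$, then $\mathcal L^n(\{|\nabla^2(\Gamma*w)|>t\})\leq C(n)\|w\|_{L^1}/t$ for all $w\in C_c^\infty(\R^n)$ and $t>0$.
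\end{itemize}

\subsection*{Reduction to smooth functions}
We use \eqref{curvature} only through two consequences of H\"older's inequality. With $q_0'=q_0/(q_0-1)$, they are
\begin{gather}
\frac1\e\int_\Omega f_\e^2\leq C,\label{willmore}\\
\left|\int f_\e\langle\nabla u_\e,\eta\rangle\right|\leq\Lambda_0^{1/q_0}\left(\int|\eta|^{q_0'}\e|\nabla u_\e|^2\right)^{1/q_0'}+o(1)\quad\text{for each }\eta\in C^1_c(\Omega;\R^{n+1}).\label{dual}
\end{gather}
The term $o(1)$ is included to allow for smoothing.

It suffices to prove the conclusions of Theorem \ref{main} on each open $\Omega'\subset\subset\Omega$. By \eqref{AC} and \eqref{willmore}, $\Delta u_\e\in L^2_{loc}$. Hence a sufficiently fine mollification $\tilde u_\e$ of $u_\e$, with $\tilde f_\e$ defined by \eqref{AC}, satisfies
\[
|\tilde u_\e|\leq c_0,\qquad\|\tilde u_\e-u_\e\|_{W^{1,2}(\Omega')}+\|\tilde f_\e-f_\e\|_{L^2(\Omega')}\leq\e^2 .
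\]
Replacing $u_\e$ by $\tilde u_\e$ changes each of
\[
W(u)/\e,\quad \e|\nabla u|^2,\quad f^2/\e,\quad f\nabla u,\quad \varphi(x,I-\nu\otimes\nu)\,\e|\nabla u|^2\quad(\varphi\in C^1_c)
\]
by $o(1)$ in $L^1(\Omega')$. For the last expression, note that its derivative with respect to $\nabla u$ is bounded by $C\e|\nabla u|$. So \eqref{bounds}, \eqref{willmore} and \eqref{dual} persist on $\Omega'$, with a larger $E_0$, and conclusion (3) for $\tilde u_\e$ implies (3) for $u_\e$. Once (3) is known, the weight $e_\e$ in the definition of $V_\e$ can be exchanged for $\e|\nabla u|^2$ in the limit, so both sequences have the same limit varifold in $\Omega'$.

\emph{From now on, $u_\e$ is smooth and satisfies \eqref{AC}, \eqref{bounds}, \eqref{willmore} and \eqref{dual}.} Direct differentiation shows that the stress-energy tensor satisfies
\begin{equation}\label{stress}
T_\e:=e_\e I-\e\nabla u\otimes\nabla u,\qquad \Div T_\e=-f\nabla u .
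\end{equation}

\section{Discrepancy bounds and monotonicity formula}\label{sec:discrepancy}
We start with the standard almost monotonicity formula.

\begin{proposition}
For balls $B_r=B_r(x_0)\subset\subset\Omega$,
\begin{equation}\label{monotonicity}
\frac{d}{dr}\left(\frac{\mu_\e(B_r)}{r^n}\right)\geq-\frac{\xi_\e(B_r)}{r^{n+1}}-\frac1{r^n}\int_{B_r}|f||\nabla u| .
\end{equation}
\end{proposition}
\begin{proof}
Take $x_0=0$. By \eqref{stress}, $\Div(T_\e x)=ne_\e-\xi_\e-f\langle\nabla u,x\rangle$, and $\langle T_\e x,x/r\rangle\leq re_\e$ on $\partial B_r$. The divergence theorem gives
\[
n\mu_\e(B_r)-\xi_\e(B_r)-r\int_{B_r}|f||\nabla u|\leq r\frac{d}{dr}\mu_\e(B_r),
\]
which is \eqref{monotonicity}.
\end{proof}

Next come three routine integral estimates. The first two are obtained by testing the equation with a function of $u$, as in \cite[Proposition 3.4]{RS06}.

\begin{lemma}\label{routine}
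For $U\subset\subset\Omega$ and $0<\tau\leq\frac12$,
\begin{align}
\mu_\e(U\cap\{|u|\geq1-\tau\})&\leq C(\tau+\e^{1/2}),\label{tail}\\
\int_{U\cap\{|u|>1\}}\frac{|W'(u)|}{\e}&\leq C\e^{1/2},\label{overshoot}\\
\int_U\e^3|\nabla^2u|^2&\leq C.\label{hessian}
\end{align}
\end{lemma}
\begin{proof}
Fix $\phi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ on $U$, and let $g$ be continuous and piecewise linear. Multiply \eqref{AC} by $g(u)\phi$ and integrate by parts. By Cauchy--Schwarz, \eqref{bounds} and \eqref{willmore},
\[
\int\left(\e g'(u)|\nabla u|^2+\frac{g(u)W'(u)}{\e}\right)\phi=-\int g(u)\big(f\phi+\e\langle\nabla u,\nabla\phi\rangle\big)\leq C\e^{1/2}\sup|g(u)| .
\]

For \eqref{tail}, take $g(s)=s-\sgn s$ if $|s|\geq1-\tau$ and $g(s)=-\tau s/(1-\tau)$ otherwise. In the first range $g'=1$ and $gW'=2|s|(1+|s|)(1-|s|)^2\geq W$. In the second range $g'\geq-2\tau$ and $gW'\geq0$. So the left side above is at least $\mu_\e(U\cap\{|u|\geq1-\tau\})-4\tau E_0$.

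For \eqref{overshoot}, take $g(s)=\min\{1,j(|s|-1)_+\}\sgn s$. Then $g'\geq0$, and $gW'$ increases to $|W'|1_{\{|s|>1\}}$ as $j\to\infty$.

Finally, \eqref{AC} and \eqref{elementary} give $\e^3(\Delta u)^2\leq2\e f^2+Ce_\e$. Together with the identity $\int|\nabla^2(\phi u)|^2=\int|\Delta(\phi u)|^2$, this proves \eqref{hessian}.
\end{proof}

We come to the main estimate.

\begin{proposition}\label{positive}
For $U\subset\subset\Omega$ we have $\xi_{\e,+}(U)\leq C\e^{1/2}$.
\end{proposition}
\begin{proof}
Put $a=\e^{-1/2}$, $h=f/\e$ and
\[
F(s)=\frac{W(s)}{\e^2}+\frac a2(1+c_0^2-s^2),\qquad P=\frac{|\nabla u|^2}{2}-F(u).
\]
Since $\xi_\e\leq\e P+C\e^{1/2}$, it is enough to bound $\int_U\e P_+$. Equation \eqref{AC} says that
\[
k:=\Delta u-au=F'(u)+h .
\]
Therefore the vector field $X=\nabla^2u\,\nabla u-k\nabla u$ satisfies
\begin{equation}\label{bochner}
\nabla P=X+h\nabla u,\qquad \Div X=|\nabla^2u|^2-k^2+a|\nabla u|^2-auk .
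\end{equation}
We multiply $X$ by the weight
\[
\psi=1-\frac{2F(u)}{\max\{|\nabla u|^2,2F(u)\}}\in[0,1],
\]
which is locally Lipschitz because $F(u)\geq a/2$. On $\{P\leq0\}$ we have $\psi=0$, so $\Div(\psi X)=0$ almost everywhere on this set.

On the open set $\{P>0\}$ we have $\nabla u\neq0$ and $\psi|\nabla u|^2=2P$. Write $X=|\nabla u|\,Y$ there, so that $\nabla^2u\,\nu=Y+k\nu$. Differentiating $\psi|\nabla u|^2=2P$ gives
\[
|\nabla u|\,\nabla\psi=2(Y+h\nu)-2\psi(Y+k\nu).
\]
From this, \eqref{bochner} and $|\nabla^2u|^2\geq|Y+k\nu|^2$ we obtain
\begin{align*}
\langle\nabla\psi,X\rangle&=2(1-\psi)|Y|^2+2h\langle Y,\nu\rangle-2\psi k\langle Y,\nu\rangle,\\
\psi\Div X&\geq\psi|Y|^2+2\psi k\langle Y,\nu\rangle+2aP-\psi\,auk .
\end{align*}
The terms containing $k\langle Y,\nu\rangle$ cancel when we add these two lines. For the remaining terms we use $2-\psi\geq1$, $2|h||Y|\leq\frac12|Y|^2+2h^2$ and
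\[
auk=\frac{a}{\e^2}\,uW'(u)-a^2u^2+auh\leq\frac{a}{\e^2}\big(uW'(u)\big)_++h^2 .
\]
The result is
\begin{equation}\label{key}
\Div(\psi X)\geq\frac12|Y|^2+2aP-3h^2-\frac{a}{\e^2}\big(uW'(u)\big)_+\quad\text{on }\{P>0\}.
\end{equation}

Let $\phi\in C_c^\infty(\Omega;[0,1])$ equal $1$ on $U$. Then
\[
\int_{\{P>0\}}\phi^2\Div(\psi X)=-2\int\phi\,\psi\langle X,\nabla\phi\rangle\leq\frac12\int_{\{P>0\}}\phi^2|Y|^2+2\int|\nabla u|^2|\nabla\phi|^2 .
\]
Insert \eqref{key}, cancel the integral of $|Y|^2$ and multiply by $\e/a$:
\[
2\int\e P_+\phi^2\leq\e^{1/2}\int\left(\frac{3f^2}{\e}\phi^2+2\e|\nabla u|^2|\nabla\phi|^2\right)+\int\frac{(uW'(u))_+}{\e}\phi^2 .
\]
The first integral on the right is bounded, by \eqref{willmore} and \eqref{bounds}. The second is at most $C\e^{1/2}$ by \eqref{overshoot}, because $uW'(u)\leq0$ where $|u|\leq1$.
\end{proof}

\section{Rectifiability}\label{sec:rectifiability}
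Fix an open set $U\subset\subset\Omega$. Let $r_0=\min\{1,\frac12\dist(U,\partial\Omega)\}$, and let $U'\subset\subset\Omega$ be the $r_0$-neighbourhood of $U$. The next inequality contains both the lower density bound and the vanishing of the discrepancy.

\begin{proposition}\label{good}
Let $0<\tau\leq\frac12$ and $\e<\min\{r_0,\tau^2/4\}$. There is a Borel set $G_\e\subset U$ with $\mu_\e(U\setminus G_\e)\leq C\tau$ such that, for all $x\in G_\e$ and $\e\leq r\leq r_0$,
\begin{equation}\label{growth}
\frac{\mu_\e(B_r(x))}{r^n}\geq c_\tau\exp\left(\int_\e^r\frac{|\xi_\e|(B_s(x))}{\mu_\e(B_s(x))}\,\frac{ds}{s}\right),
\end{equation}
where $c_\tau>0$ does not depend on $\e$, $x$ or $r$.
\end{proposition}
\begin{proof}
The measure $\lambda_\e=(|f||\nabla u|+\e^{-1/2}\xi_{\e,+})1_{U'}\,dx$ has mass at most $C$, by \eqref{bounds}, \eqref{willmore} and Proposition \ref{positive}. Define the relatively closed set
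\[
G_\e=\big\{x\in U:\ |u(x)|\leq1-\tau,\ \ \lambda_\e(B_r(x))\leq\tau^{-1}\mu_\e(B_r(x))\text{ for all }r\leq r_0\big\}.
\]
Then $\mu_\e(U\setminus G_\e)\leq C\tau$ by \eqref{tail} and (A). Fix $x\in G_\e$ and write $B_r=B_r(x)$.

\emph{Radii $r\leq\e$.} We have $\xi_{\e,+}(B_r)\leq\e^{1/2}\tau^{-1}\mu_\e(B_r)\leq\frac12\mu_\e(B_r)$. Since $e_\e=\xi_\e+2W(u)/\e$, it follows that $\mu_\e(B_r)\leq4\e^{-1}\int_{B_r}W(u)$. Let $m(r)$ be the mean value of $W(u)$ over $B_r$, that is, of $W(u(x+rz))$ over $|z|<1$. By \eqref{elementary},
\[
m'(r)\geq-\frac1{|B_r|}\int_{B_r}|W'(u)||\nabla u|\geq-2c_0\frac{\mu_\e(B_r)}{|B_r|}\geq-\frac{8c_0}{\e}\,m(r).
\]
As $m(0)=W(u(x))\geq\tau^2/2$, we get
\begin{equation}\label{start}
\e^{-n}\mu_\e(B_\e)\geq|B_1|\,m(\e)\geq\tfrac12|B_1|\exp(-8c_0)\,\tau^2 .
\end{equation}

\emph{Radii $r\geq\e$.} Divide \eqref{monotonicity} by the energy ratio and use $-\xi_\e=|\xi_\e|-2\xi_{\e,+}$. By the definition of $G_\e$,
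\[
\frac{d}{ds}\log\frac{\mu_\e(B_s)}{s^n}\geq\frac{|\xi_\e|(B_s)}{s\,\mu_\e(B_s)}-\frac1\tau\left(\frac{2\e^{1/2}}{s}+1\right)\qquad\text{for }s\leq r_0 .
\]
The integral of the bracket over $[\e,1]$ is at most $2\e^{1/2}|\log\e|+1\leq3$. Integrating from $\e$ to $r$ and using \eqref{start} gives \eqref{growth}.
\end{proof}

\begin{proposition}\label{density}
For $\mu$-a.e.\ $x\in\Omega$ we have $\liminf_{r\to0}r^{-n}\mu(B_r(x))>0$.
\end{proposition}
\begin{proof}
Fix $\tau$. For small $\delta>0$ let $K_\delta$ be the closure of $\bigcup_{\e<\delta}G_\e$, and let $K=\bigcap_\delta K_\delta$. The set $U\setminus K_\delta$ is open, so $\mu(U\setminus K_\delta)\leq\liminf\mu_\e(U\setminus G_\e)\leq C\tau$. Letting $\delta\to0$ gives $\mu(U\setminus K)\leq C\tau$.

Each $x\in U\cap K$ is the limit of points $x_\e\in G_\e$ along a subsequence. Applying \eqref{growth} to $B_{r/2}(x_\e)$ gives $\mu(B_r(x))\geq c_\tau(r/2)^n$ for all $r\leq r_0$. Since $\tau$ and $U$ are arbitrary, the claim follows.
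\end{proof}

\begin{proposition}\label{vanishing}
We have $\xi_\e\to0$ in $L^1_{loc}(\Omega)$. Consequently $\|V\|=\mu$ and $\e|\nabla u_\e|^2dx\to\mu$.
\end{proposition}
\begin{proof}
For $r=r_0$ the left side of \eqref{growth} is at most $E_0r_0^{-n}$, so the integral on the right is at most some $C_\tau$. Hence each $x\in G_\e$ is the centre of a ball $B$ of radius at most $r_0$ with $|\xi_\e|(B)\leq C_\tau\mu_\e(B)/\log(r_0/\e)$. By (A) and $|\xi_\e|\leq e_\e$,
\[
|\xi_\e|(U)\leq|\xi_\e|(G_\e)+\mu_\e(U\setminus G_\e)\leq\frac{C\,C_\tau}{\log(r_0/\e)}+C\tau .
\]
Let $\e\to0$ and then $\tau\to0$. The consequences follow because $e_\e=|\xi_\e|$ on $\{\nabla u=0\}$ and $\e|\nabla u|^2=e_\e+\xi_\e$.
\end{proof}

\begin{theorem}\label{rectifiable}
The varifold $V$ is rectifiable and $\int_\Omega|H_V|^{q_0}d\|V\|\leq\Lambda_0$.
\end{theorem}
\begin{proof}
We have $T_\e=e_\e(I-\nu\otimes\nu)-\xi_\e\,\nu\otimes\nu$ where $\nabla u\neq0$, and $T_\e=-\xi_\e I$ elsewhere. Proposition \ref{vanishing}, \eqref{stress} and \eqref{dual} therefore give
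\[
|\delta V(\eta)|=\lim_{\e\to0}\left|\int T_\e\cdot\nabla\eta\right|=\lim_{\e\to0}\left|\int f_\e\langle\nabla u_\e,\eta\rangle\right|\leq\Lambda_0^{1/q_0}\|\eta\|_{L^{q_0'}(\|V\|)} .
\]
By duality, $H_V$ exists and obeys the stated bound. Rectifiability follows from Proposition \ref{density} and (B).
\end{proof}

\section{Integrality}\label{sec:integrality}
Conclusions (2) and (3) of Theorem \ref{main} are now proved. The following statement completes the proof of (1).

\begin{theorem}\label{integral}
The multiplicity $\theta$ of $V$ belongs to $\sigma\mathbb N$ at $\mu$-a.e.\ point.
\end{theorem}

We first blow up. By \eqref{willmore} we may assume that $\e^{-1}f_\e^2\,dx$ converges to a finite measure $\beta$. Since $V$ is rectifiable, at $\mu$-a.e.\ $x_0$ its rescalings converge to a hyperplane with multiplicity $\theta(x_0)$, and $\mu(\bar B_r(x_0))=O(r^n)$. By (A), also $\beta(\bar B_r(x_0))=O(r^n)$ for $\mu$-a.e.\ $x_0$. Fix such a point.

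The function $\tilde u(x)=u_\e(x_0+rx)$ solves \eqref{AC} with parameter $\tilde\e=\e/r$ and right side $\tilde f(x)=rf_\e(x_0+rx)$. Its varifold is the rescaling of $V_\e$, and
\[
\int_{B_2}\tilde e_{\tilde\e}=r^{-n}\mu_\e(B_{2r}(x_0)),\qquad\int_{B_2}\frac{\tilde f^2}{\tilde\e}=r^{2-n}\int_{B_{2r}(x_0)}\frac{f_\e^2}{\e}.
\]
As $\e\to0$, the upper limits of these quantities are $O(1)$ and $O(r^2)$ respectively. Let $r\to0$, and choose $\e=\e(r)\leq r^2$ sufficiently small. After a rotation and a change of notation, this diagonal sequence reduces Theorem \ref{integral} to the following proposition.

\begin{proposition}\label{flat}
Let $u_\e$ be smooth solutions of \eqref{AC} in $B_2$ which satisfy \eqref{bounds} and $\e^{-1}\int_{B_2}f_\e^2\to0$. If $V_\e$ converges to the plane $\R^n\times\{0\}$ with constant multiplicity $\theta>0$, then $\theta\in\sigma\mathbb N$.
\end{proposition}

Two lemmas are needed. The first is a form of Allard's strong constancy lemma \cite{All86}. It will show that most vertical lines carry energy close to $\theta$. The second counts the transitions on one line. Let $D$ be the open unit ball of $\R^n$.

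\begin{lemma}\label{constancy}
Let $g_\e$, $b_\e$ and $A_\e$ be smooth scalar, vector and matrix fields on $D$ with
\[
\nabla g_\e=\Div A_\e+b_\e,\qquad\|A_\e\|_{L^1(D)}+\|b_\e\|_{L^1(D)}\to0 .
\]
Suppose that $g_\e$ is bounded in $L^1(D)$ and $\int g_\e\zeta\to0$ for all $\zeta\in C_c(D)$. Then $g_\e\to0$ in measure.
\end{lemma}
\begin{proof}
It suffices to show that $\zeta g_\e\to0$ in measure for each $\zeta\in C_c^\infty(D)$. We have $\nabla(\zeta g_\e)=\Div(\zeta A_\e)+w_\e$, where $w_\e=g_\e\nabla\zeta-A_\e\nabla\zeta+\zeta b_\e$. Taking the divergence and convolving with $\Gamma$ gives
\[
\zeta g_\e=\sum_{i,j}\partial_i\partial_j\big(\Gamma*(\zeta A_\e^{ij})\big)+\sum_i(\partial_i\Gamma)*w_\e^i .
\]
The first sum tends to $0$ in measure by (C). The fields $w_\e$ are bounded in $L^1$, vanish outside the support of $\zeta$, and tend to $0$ weakly as measures. So for any continuous kernel $K$ we have $K*w_\e^i\to0$ pointwise and boundedly on $D$. Moreover
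\[
\|(\partial_i\Gamma-K)*w_\e^i\|_{L^1(D)}\leq\|\partial_i\Gamma-K\|_{L^1(2D)}\|w_\e\|_{L^1},
\]
and $K$ can be chosen to make this uniformly small, since $\partial_i\Gamma\in L^1_{loc}$. Thus the second sum tends to $0$ in $L^1(D)$.
\end{proof}

\begin{lemma}\label{line}
Fix $0<\tau\leq\frac12$ and put $\sigma_\tau=\int_{-1+\tau}^{1-\tau}\sqrt{2W}$. Let $v_\e\in C^2([-1,1])$ satisfy
\[
\int_{-1}^1\left(\e^3|v_\e''|^2+\frac{W(v_\e)}{\e}\right)\leq C,\qquad\int_{-1}^1\left|\frac{\e|v_\e'|^2}{2}-\frac{W(v_\e)}{\e}\right|\to0 .
\]
Then for small $\e$ there is an interval $I_\e$ with $[-\frac12,\frac12]\subset I_\e\subset[-\frac34,\frac34]$ such that
\[
\int_{I_\e\cap\{|v_\e|<1-\tau\}}\sqrt{2W(v_\e)}\,|v_\e'|\in\sigma_\tau\mathbb Z .
\]
\end{lemma}
\begin{proof}
By \eqref{elementary}, the set $\{|v_\e|\leq1-\tau\}$ has measure at most $C\e/\tau^2$. For small $\e$ we can therefore choose $I_\e$ with both endpoints outside this set.

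We claim that $v_\e'\neq0$ on $I_\e\cap\{|v_\e|<1-\tau\}$ for small $\e$. Suppose that $t_0$ is a critical point in this set, and let $w(s)=v_\e(t_0+\e s)$ for $|s|\leq1$. Then $w'(0)=0$ and $\int|w''|^2\leq C$, so $|w'(s)|\leq C|s|^{1/2}$ and $|w(s)-w(0)|\leq C|s|^{3/2}$. Since $W(w(0))\geq\tau^2/2$, there is $s_\tau\in(0,1]$, independent of $\e$, such that $W(w)-\frac12|w'|^2\geq\tau^2/4$ for $|s|\leq s_\tau$. Changing variables back gives
\[
\int_{-1}^1\left|\frac{\e|v_\e'|^2}{2}-\frac{W(v_\e)}{\e}\right|\geq\frac{s_\tau\tau^2}{2},
\]
which is impossible for small $\e$.

So $v_\e$ is strictly monotone on each component of $I_\e\cap\{|v_\e|<1-\tau\}$, and $|v_\e|=1-\tau$ at both ends of the component. Each component therefore contributes exactly $\sigma_\tau$ to the integral.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
The results of the previous sections apply to this sequence, with $q_0=2$. Write $x=(y,t)\in\R^n\times\R$, let $Q=D\times(-1,1)\subset\subset B_2$, and set
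\[
d_\e=|\xi_\e|+\e|\nabla_yu|^2+e_\e1_{\{|t|\geq1/2\}} .
\]
Then $\int_Qd_\e\to0$. For the first and third terms this follows from Proposition \ref{vanishing}. For the second it follows from $\e|\nabla_yu|^2\leq2(1-\nu_{n+1}^2)e_\e$ and the convergence of $V_\e$ to a horizontal plane.

Choose $\chi\in C_c^\infty((-1,1);[0,1])$ equal to $1$ on $[-\frac12,\frac12]$, and put
\[
g_\e(y)=\int_{-1}^1e_\e(y,t)\chi(t)\,dt-\theta .
\]
These functions are bounded in $L^1(D)$ and tend weakly to $0$, because $\mu=\|V\|$. Integrating the first $n$ components of \eqref{stress} against $\chi(t)\,dt$ gives $\nabla g_\e=\Div A_\e+b_\e$, where
\[
A_\e=\int_{-1}^1\e\,\nabla_yu\otimes\nabla_yu\,\chi\,dt,\qquad b_\e=-\int_{-1}^1\big(\e\,\partial_tu\,\chi'+f\chi\big)\nabla_yu\,dt .
\]
Both tend to $0$ in $L^1(D)$, by $\int_Q\e|\nabla_yu|^2\to0$ and Cauchy--Schwarz. By Lemma \ref{constancy}, $g_\e\to0$ in measure.

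Fix $0<\tau\leq\frac12$ and let $\e\leq\tau^2$. By \eqref{tail}, \eqref{hessian} and Chebyshev's inequality, there is $C$ independent of $\tau$ and $\e$ such that
\begin{equation}\label{slice}
\int_{-1}^1\Big(\e^3|\partial_t^2u|^2+e_\e+\tau^{-1}e_\e1_{\{|u|\geq1-\tau\}}\Big)(y,t)\,dt\leq C
\end{equation}
for all $y$ in a set of measure at least $|D|/2$. Since $g_\e$ and $\int d_\e\,dt$ tend to $0$ in measure, we can pick $y_\e$ in this set with
\begin{equation}\label{small}
|g_\e(y_\e)|+\int_{-1}^1d_\e(y_\e,t)\,dt\to0 .
\end{equation}

Let $v_\e(t)=u_\e(y_\e,t)$. Using $(p-q)^2\leq|p^2-q^2|$ for $p,q\geq0$, we have on the line $y=y_\e$
\[
0\leq e_\e-\sqrt{2W(v_\e)}\,|v_\e'|\leq\frac{\e|\nabla_yu|^2}{2}+\left|\frac{\e|v_\e'|^2}{2}-\frac{W(v_\e)}{\e}\right|\leq d_\e .
\]
In particular, Lemma \ref{line} applies to $v_\e$. By \eqref{small},
\[
\theta=\int_{I_\e}e_\e(y_\e,t)\,dt+o(1)=\int_{I_\e}\sqrt{2W(v_\e)}\,|v_\e'|\,dt+o(1).
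\]
The part of the last integral where $|v_\e|<1-\tau$ lies in $\sigma_\tau\mathbb Z$, and the rest is at most $C\tau$ by \eqref{slice}. Letting $\e\to0$ gives $\dist(\theta,\sigma_\tau\mathbb Z)\leq C\tau$. Since $\sigma_\tau\to\sigma$ as $\tau\to0$, we conclude that $\theta\in\sigma\mathbb N$. This proves the proposition, and with it Theorems \ref{integral} and \ref{main}.
\end{proof}

\end{document}
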